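# A countable Borel equivalence relation that is not Borel bounded, and a dichotomy for Turing invariant functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that not every countable Borel equivalence relation is Borel bounded, answering a question of Boykin and Jackson. Counterexamples include Turing equivalence, every universal countable Borel equivalence relation, and the free part of the shift of the free group $\mathbb F_2$. Previously, counterexamples were known only under Martin's conjecture. We also prove a dichotomy for all Borel Turing invariant functions $f$: either $f(x)\ge_T x$ on a cone, or one fixed function dominates every function computable from $f(x)$, for all $x$ on a cone.

## 1. Introduction

For $g,h\in\omega^\omega$, write $g\le^*h$ and $g=^*h$ if the relation holds at all but finitely many arguments. We say that $h$ *dominates* $g$ if $g\le^*h$. Let $\lambda$ be the coin-tossing measure on $2^\omega$.

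### 1.1 Borel boundedness

A countable Borel equivalence relation $E$ on $Y$ is *Borel bounded* if for every Borel $\varphi\colon Y\to\omega^\omega$ there is a Borel $\psi\colon Y\to\omega^\omega$ such that
$$\varphi(y)\le^*\psi(y)\qquad\text{and}\qquad y\mathrel Ey'\implies\psi(y)=^*\psi(y').$$

Boykin and Jackson [BJ] introduced this notion to study the union problem: is an increasing union of hyperfinite relations hyperfinite? They showed that such a union is hyperfinite exactly when it is Borel bounded. They left open whether every countable Borel equivalence relation is Borel bounded.

Thomas [T] showed that Martin's conjecture implies that weakly universal relations are not Borel bounded. Here $E$ is *weakly universal* if every countable Borel equivalence relation has a countable-to-one Borel homomorphism to $E$. Coskey and Schneider [CS] extended this conditional result to related properties. To my knowledge, no unconditional counterexample was known.

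Conley and Marks [CM] proved an unboundedness theorem for a special class of functions. For every locally finite nonsmooth Borel graph, they found a Borel $\varphi$ such that, for every sequence $(A_n)$ of Borel complete sections, some point $y$ satisfies $d(y,A_n)<\varphi(y)(n)$ for all $n$.

Our first theorem treats both kinds of functions. Call $\psi\colon Y\to\omega^\omega$ *coarsely invariant* if
$$y\mathrel Ey'\implies\sup_n|\psi(y)(n)-\psi(y')(n)|<\infty .$$
The functions $\psi$ in the definition of Borel boundedness are coarsely invariant. So are the distance functions $y\mapsto(d(y,A_n))_n$.

**Theorem A.** *Let $E$, on the space $Y$, be any of the following:*

1. *the connectedness relation of the acyclic Borel graph of degree at most $5$ constructed in Section 3;*
2. *the orbit relation on the free part of the shift $2^\Gamma$, where $\Gamma$ is a countable group containing $\mathbb F_2$;*
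3. *Turing equivalence, or any weakly universal countable Borel equivalence relation.*

*There is a Borel $\varphi\colon Y\to\omega^\omega$ such that, for every coarsely invariant Borel $\psi\colon Y\to\omega^\omega$, some $y\in Y$ satisfies*
$$\psi(y)(n)<\varphi(y)(n)\quad\text{for all but finitely many }n.$$
*In particular, $E$ is not Borel bounded.*

These relations therefore also fail the weaker property called *Borel non-dominating* in [CS]. I know of no earlier treeable counterexample, even a conditional one.

As in [CM], no single measure or topology detects the failure. For any Borel probability measure, one function dominates $\varphi(y)$ for almost every $y$. For any compatible Polish topology, $E$ is hyperfinite, hence Borel bounded, on an invariant comeager set.

### 1.2 Turing invariant functions

A function $f\colon2^\omega\to2^\omega$ is *Turing invariant* if $x\equiv_Ty$ implies $f(x)\equiv_Tf(y)$. A *cone* is a set $\{x:x\ge_Tz\}$. A set is *cofinal* if it meets every cone.

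Part I of Martin's conjecture asserts, under determinacy, that a Turing invariant $f$ either has constant degree on a cone or satisfies $f(x)\ge_Tx$ on a cone. It is open even for Borel $f$. The known cases are as follows.

- Slaman and Steel [SS] proved it for uniformly invariant functions and for functions with $f(x)\le_Tx$.
- Lutz and Siskind [LS] proved it for order-preserving functions and for *measure-preserving* functions. The latter are those for which every real is computable from $f(x)$ on some cone.
- Steifer [St] recently proved that countable-to-one Borel invariant functions have cofinal range, and deduced that Turing equivalence is not universal. His argument, combined with [LS], gives Part I for these functions.

Our second theorem needs no hypothesis on $f$ beyond definability and invariance.

**Theorem B.** *Let $f\colon2^\omega\to2^\omega$ be Borel and Turing invariant. Exactly one of the following holds.*

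- **(a)** *$f(x)\ge_Tx$ on a cone.*
- **(b)** *There is $h\in\omega^\omega$ such that, for all $x$ on a cone, $h$ dominates every function computable from $f(x)$.*

*In case (b), moreover:*

- **(b1)** *for all $x$ on a cone, $f(x\oplus r)\equiv_Tf(x)$ for $\lambda$-almost every $r$;*
- **(b2)** *for every Borel $\beta\colon\omega^\omega\to\omega^\omega$ there is $h_\beta$ such that, for all $x$ on a cone, $\beta(g)\le^*h_\beta$ for every $g\le_Tf(x)$.*

*Under $\mathrm{ZF}+\mathrm{DC}+\mathrm{AD}$, the same holds for arbitrary Turing invariant $f$ and arbitrary $\beta$.*

To conclude (a), Lutz and Siskind need $f(x)$ to compute each given real on a cone. By Theorem B, it suffices that $f(x)$ compute a function escaping each given bound. Countable-to-one functions are also covered, since they violate (b1).

One ingredient is a local statement. Steifer [St, Lemma 3.1] obtained its second alternative when $f$ is countable-to-one.

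**Theorem C.** *Let $f$ be Borel and Turing invariant, and let $t\in2^\omega$. Either $f(t\oplus r)$ lies in one fixed Turing degree for almost every $r$, or $t\le_Tf(t\oplus r)$ for almost every $r$.*

**What is not proved.** Theorem B does not settle Part I of Martin's conjecture. It reduces Part I to showing that functions satisfying (b) have constant degree on a cone. Theorem A does not settle the union problem, since our examples are not increasing unions of hyperfinite relations.

### 1.3 Methods and quoted results

The main new tool is a Borel matching, built in Section 2. Picture a family of vertices, each with one port for every $s\in2^\omega$, and edges joining some pairs of ports. A game shows that the vertices cannot cover all edges by each claiming, in a Borel way, a null set of ports. On the other hand, they can do this if the two ends of each edge share a function that is large infinitely often. Strong ergodicity turns a Borel bound into such a shared function.

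The game builds on Marks's determinacy method [M]. The use of vertex identifiers from an auxiliary graph comes from Brandt, Chang, Grebík, Grunau, Rozhoň and Vidnyánszky [B+]. Our auxiliary graph is a labelled version of the graph $\mathbb G_0$ of [KST].

The proof of Theorem C shares with [St] the scheme of tagging outputs with finite information and correcting errors by majority votes. To remove the countable-to-one hypothesis, we use a profinite action and encode $t$ in a word problem. The groups are of the kind used by Kassabov [K] to construct expanders.

Besides standard descriptive set theory, we use the following results.

**(F1)** Borel games with countably many possible moves are determined [Ma].

**(F2)** If Borel sets $A_e\subseteq2^\omega$, $e\in\omega$, have cofinal union, then some $A_e$ contains a compact set meeting every Turing degree in some cone. This is Martin's pointed perfect tree theorem; see [MSS, Lemma 3.5] and [LS, §2.2]. In particular, a cofinal Turing invariant Borel set contains a cone.

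**(F3)** Let $\mathbb F_2$ act on $2^{\mathbb F_2}$ by the shift, with the coin-tossing measure. If a Borel map $g$ into $\omega^\omega$ satisfies $g(\gamma s)=^*g(s)$ for all $\gamma$ and almost all $s$, then $g$ maps a conull set into one $=^*$-class [JS], [HK, Appendix A].

**(F4)** The connectedness relation of a locally countable acyclic Borel graph is Borel reducible to the orbit relation on the free part of $2^{\mathbb F_2}$ [JKL, §3].

**(F5)** If $R$ is a finitely generated associative ring with $1$, then the group $EL_3(R)$ generated by the elementary $3\times3$ matrices has property (T) [EJ].

Throughout, $(\Phi_e)$ enumerates the Turing functionals, and $\langle\cdot,\cdot\rangle$ is a computable pairing bijection. We identify finite objects with their numerical codes. Sequences of finite objects are coded computably as elements of $2^\omega$.

## 2. A Borel matching

### 2.1 A labelled forest

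Fix a computable sequence $(w_k,\sigma_k^0,\sigma_k^1)_{k\in\omega}$ of triples of finite binary strings, with $|w_k|=k$, such that

$$\text{for all strings }w,\sigma,\sigma'\text{ there is }k\text{ with }w\subseteq w_k\text{ and }(\sigma_k^0,\sigma_k^1)=(\sigma,\sigma').\tag{1}$$

To obtain one, list all triples $(w,\sigma,\sigma')$, assign them increasing indices $k\ge|w|$, and pad $w$ with zeros. At unused indices take $(0^k,\emptyset,\emptyset)$.

Let $H$ be the graph on $2^\omega$ with edges
$$\{w_k0v,\;w_k1v\}\qquad(k\in\omega,\ v\in2^\omega).$$
This edge has *level* $k$. Its *label* at the endpoint $w_kiv$ is $\sigma_k^i$.

Define a labelled graph $H_m$ on $2^m$ in the same way, using $k<m$ and $v\in2^{m-k-1}$. The graph $H_{m+1}$ consists of two copies of $H_m$ joined by one edge. So every $H_m$ is a tree. A cycle in $H$ would restrict to a cycle in some $H_m$, so $H$ is acyclic.

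For $v\in2^m\setminus\{0^m\}$, let $\pi(v)$ be the label at $v$ of the first edge of the path from $v$ to $0^m$ in $H_m$. Put $\pi(0^m)=\emptyset$. Every edge of a rooted tree is the first edge on the path to the root from one of its endpoints. This gives:

**Lemma 2.1.** *Let $\{v,v'\}$ be an edge of $H$ of level less than $m$, with labels $\sigma$ at $v$ and $\sigma'$ at $v'$. Then $\pi(v{\restriction}m)=\sigma$ or $\pi(v'{\restriction}m)=\sigma'$.* ∎

### 2.2 Matched pairs

Let $V$ be the Polish space of pairs $a=(u,T)$, where

- $u=(u_n)_{n\in\omega}$ is a sequence in $2^\omega$, whose terms we call *rows*;
- $T=(T_n)_{n\in\omega}$ is a sequence of finite tables $T_n\colon2^n\to\omega$.

Let $X=V\times2^\omega$. For $p=(u,T,s)\in X$, define $M(p),L(p)\in\omega^\omega$ by
$$T_{n+1}(s{\restriction}(n+1))=\langle M(p)(n),\,L(p)(n)\rangle .$$

Say that $p=(u,T,s)$ and $p'=(u',T',s')$ are *matched* if $L(p)=L(p')$ and, for every $n$:

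- **(M1)** $M(p)(n)$ is the code of $T'_n$, and $M(p')(n)$ is the code of $T_n$;
- **(M2)** $\{u_n,u'_n\}$ is an edge of $H$ of level $L(p)(n)$, with label $s{\restriction}(n+1)$ at $u_n$ and label $s'{\restriction}(n+1)$ at $u'_n$.

This relation is Borel, symmetric and irreflexive.

A point $p$ determines and computes its partner $p'$, if it has one. Indeed, (M1) gives $T'$. Flipping bit $L(p)(n)$ of $u_n$ gives $u'_n$. The labels in (M2) give $s'$. So every point has at most one partner, and matched points satisfy
$$L(p)\le_Tp\equiv_Tp'.\tag{2}$$

**Lemma 2.2.** *Let $N\subseteq X$ be Borel. Suppose that for every $a\in V$ there is $s$ with $(a,s)\notin N$. Then there is a matched pair with both points outside $N$.*

*Proof.* A *condition* is a finite partial function from $\omega\times\omega$ to $2$. Consider the following game. In round $n$:

- Player I plays a number $m_n$ and a condition $q_n$.
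- Player II then plays a table $T_n\colon2^n\to\omega$, a bit $s(n)$ and a condition $\bar q_n$.

The rules are
$$q_0\subseteq\bar q_0\subseteq q_1\subseteq\bar q_1\subseteq\cdots,\qquad n\times n\subseteq\operatorname{dom}\bar q_n,\qquad T_n(s{\restriction}n)=m_n .$$
A legal move is always available. The *outcome* is $(u,T,s)$, where $u_n(k)=(\bigcup_iq_i)(n,k)$. Player II wins if the outcome is not in $N$. By (F1), the game is determined.

*Player I has no winning strategy.* Let $\tau$ be any strategy for I. We construct one $a=(u,T)$ such that, for every $s$, the point $(a,s)$ is the outcome of a run following $\tau$. By hypothesis, one of these runs is then won by II.

For each $\sigma\in2^{<\omega}$ we build a position $P_\sigma$ following $\tau$. It consists of $|\sigma|$ complete rounds in which II's bits form $\sigma$, followed by I's next move $(m_\sigma,q_\sigma)$. We also maintain a condition $c$. It only grows, and it extends every condition played in any position built so far.

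Let $P_\emptyset$ be the first move of $\tau$, and set $c=q_\emptyset$. Suppose $P_\sigma$ has been built for every $\sigma\in2^n$. Define $T_n(\sigma)=m_\sigma$, and extend $c$ so that its domain contains $n\times n$. Now treat the strings $\sigma i\in2^{n+1}$ one at a time. Extend $P_\sigma$ by the legal move $(T_n,i,c)$ and by $\tau$'s reply. Call the result $P_{\sigma i}$, and replace $c$ by $q_{\sigma i}$.

Let $u$ be given by the union of all values of $c$. For every $s$, the positions $P_{s\restriction n}$ form a run following $\tau$ with outcome $(u,T,s)$, as required.

*Combining two runs.* It follows that II has a winning strategy. We construct two runs in which II follows it, using primes for the second run. We also choose numbers $k_0,k_1,\dots$. Once $k_j$ is chosen for all $j<n$, let $q^{[n]}$ denote the result of flipping a condition $q$ at the points $(j,k_j)$, $j<n$.

Before round $n$ we will have numbers $m_n,m'_n$ and a condition $c_n$ such that:

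- $c_n$ is defined at $(j,k_j)$ for all $j<n$;
- $c_n$ extends all conditions played so far in the first run;
- $c_n^{[n]}$ extends all conditions played so far in the second run.

Start with $m_0=m'_0=0$ and $c_0=\emptyset$.

In round $n$ of the first run, let I play $(m_n,c_n)$, and let II answer $(T_n,s(n),\bar q_n)$. In round $n$ of the second run, let I play $(m'_n,\bar q_n^{[n]})$, and let II answer $(T'_n,s'(n),\bar q'_n)$. Put $d=(\bar q'_n)^{[n]}$, which extends $\bar q_n$.

By (1), choose $k_n$ such that $w_{k_n}$ extends the finite partial function $d(n,\cdot)$ and
$$(\sigma^0_{k_n},\sigma^1_{k_n})=(s{\restriction}(n+1),\ s'{\restriction}(n+1)).$$
Obtain $c_{n+1}$ from $d$ by extending row $n$ to $w_{k_n}0$. Since $(n,k_n)\notin\operatorname{dom}d$, the condition $c_{n+1}^{[n+1]}$ extends $\bar q'_n$. Finally, put
$$m_{n+1}=\langle T'_n,k_n\rangle,\qquad m'_{n+1}=\langle T_n,k_n\rangle .$$

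Let $p,p'$ be the two outcomes. Neither is in $N$. The rule on tables gives (M1) and $L(p)(n)=L(p')(n)=k_n$. The row $u_n$ extends $w_{k_n}0$, and $u'_n$ differs from it exactly at $k_n$. By the choice of $k_n$, (M2) holds. So $p$ and $p'$ are matched. ∎

### 2.3 Shared functions are small

For $h,h'\in\omega^\omega$, write $h\approx h'$ if $|h(n)-h'(n)|=O(n^2)$. This is an equivalence relation.

**Proposition 2.3.** *Let $\Omega\subseteq2^\omega$ be Borel and conull, and let $\psi_i\colon V\times\Omega\to\omega^\omega$ be Borel for $i\in\omega$. Suppose that, for each $a$ and $i$, the function $\psi_i(a,\cdot)$ maps a conull set into countably many $\approx$-classes. Then there are matched points $p,p'\in V\times\Omega$ such that, for all $i,j$,*
$$\psi_i(p)\approx\psi_j(p')\implies\psi_i(p)\le^*L(p).$$

*Proof.* For $u\in(2^\omega)^\omega$ and $h\in\omega^\omega$, let $C(u,h)$ be the set of $s\in2^\omega$ such that
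$$\exists c\ \exists^\infty n\ \exists m\quad|m-h(n)|\le cn^2\ \text{ and }\ \pi(u_n{\restriction}m)=s{\restriction}(n+1).$$
This condition is Borel in $(u,h,s)$, and it depends on $h$ only through its $\approx$-class. For fixed $c$ and $n$, the set of $s$ admitting such an $m$ has measure at most $(2cn^2+1)2^{-n-1}$. By Borel–Cantelli, $C(u,h)$ is null.

Let $N$ be the Borel set of all $p=(u,T,s)$ such that either $s\notin\Omega$, or $s\in\Omega$ and $s\in C(u,\psi_i(p))$ for some $i$. For fixed $a=(u,T)$, the section $N_a$ is covered by a null set together with countably many sets $C(u,h)$. Hence $N_a$ is null. Lemma 2.2 gives matched points $p=(u,T,s)$ and $p'=(u',T',s')$ outside $N$.

Suppose that $h=\psi_i(p)\approx\psi_j(p')$ and that $h(n)>L(p)(n)$ for infinitely many $n$. For each such $n$, (M2) and Lemma 2.1 give
$$\pi(u_n{\restriction}h(n))=s{\restriction}(n+1)\quad\text{or}\quad\pi(u'_n{\restriction}h(n))=s'{\restriction}(n+1).$$
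One of these holds infinitely often. So $s\in C(u,\psi_i(p))$ or $s'\in C(u',h)=C(u',\psi_j(p'))$. This contradicts $p,p'\notin N$. ∎

## 3. Proof of Theorem A

Identify $2^\omega$ with $2^{\mathbb F_2}$ using a computable enumeration of $\mathbb F_2$. Then $\mathbb F_2$ acts on $2^\omega$ by computable measure-preserving maps. Let $\Omega$ be the free part of this action. It is Borel, invariant and conull.

**Lemma 3.1.** *Let $g\colon\Omega\to\omega^\omega$ be Borel, and suppose that $g(\gamma s)-g(s)$ is a bounded sequence for all $\gamma$ and $s$. Then $g$ maps a conull set into one $\approx$-class.*

*Proof.* Choose $\xi_n\in\{0,\dots,(n+1)^2-1\}$ uniformly and independently, and put
$$g_\xi(s)(n)=\left\lfloor\frac{g(s)(n)+\xi_n}{(n+1)^2}\right\rfloor .$$
For fixed $s$ and $\gamma$, the probability that $g_\xi(s)(n)\ne g_\xi(\gamma s)(n)$ is at most $|g(s)(n)-g(\gamma s)(n)|/(n+1)^2$. This is summable in $n$.

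By Borel–Cantelli and Fubini, there is $\xi$ such that $g_\xi(\gamma s)=^*g_\xi(s)$ for all $\gamma$ and almost all $s$. By (F3), there is $h$ with $g_\xi(s)=^*h$ for almost all $s$. For these $s$ we have $g(s)\approx((n+1)^2h(n))_n$. ∎

Define a Borel graph $G$ on $Y=V\times\Omega$ with two kinds of edges:

- *shift edges* $\{(a,s),(a,\gamma s)\}$, where $\gamma$ is one of the two free generators of $\mathbb F_2$;
- *matching edges* $\{p,p'\}$, where $p,p'\in Y$ are matched.

Every point has degree at most $5$. Let $E_G$ be the connectedness relation of $G$.

**Lemma 3.2.** *$G$ is acyclic.*

*Proof.* The shift edges form a forest. So a simple cycle must contain matching edges, say $e_1,\dots,e_k$ in cyclic order. Between $e_i$ and $e_{i+1}$, with indices taken mod $k$, the cycle follows shift edges from a point $(a_i,s_i)$ to a point $(a_i,s'_i)$. We have $s_i\ne s'_i$, because every point has at most one partner.

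Choose $n$ such that $s_i{\restriction}(n+1)\ne s'_i{\restriction}(n+1)$ for all $i$. By (M2), the $n$th rows of $a_1,\dots,a_k$ form a closed walk in $H$. Consecutive edges of this walk have different labels at their common vertex, so they are distinct. A forest has no such closed walk. ∎

*Proof of Theorem A.* For case (1), let $\varphi(p)(n)=L(p)(n)+1$. Let $\psi$ be Borel and coarsely invariant for $E_G$. By Lemma 3.1, each $\psi(a,\cdot)$ maps a conull set into one $\approx$-class.

Apply Proposition 2.3 with every $\psi_i$ equal to $\psi$. The resulting points $p,p'$ are adjacent in $G$, so $\psi(p)\approx\psi(p')$. Hence $\psi(p)\le^*L(p)$, which proves case (1).

Next we show that the conclusion passes to any countable Borel equivalence relation $E'$, on a space $Y'$, that receives a countable-to-one Borel homomorphism $\theta$ from $E_G$. By the Lusin–Novikov theorem, there are partial Borel functions $\eta_i$, with Borel domains, whose values at $y$ enumerate $\theta^{-1}(y)$. Put
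$$\varphi'(y)(n)=\max\{\varphi(\eta_i(y))(n):i\le n,\ y\in\operatorname{dom}\eta_i\},$$
where $\max\emptyset=0$. Then $\varphi(p)\le^*\varphi'(\theta(p))$ for every $p$.

If $\psi'$ is Borel and coarsely invariant for $E'$, then $\psi'\circ\theta$ is coarsely invariant for $E_G$. So for some $p$ and all large $n$,
$$\psi'(\theta(p))(n)<\varphi(p)(n)\le\varphi'(\theta(p))(n).$$

It remains to supply $\theta$ in cases (2) and (3). For the free part of $2^{\mathbb F_2}$, use Lemma 3.2 and (F4).

If $\mathbb F_2\le\Gamma$, extension by zeros is an injective homomorphism from the free part of $2^{\mathbb F_2}$ to the free part of $2^\Gamma$. Indeed, an element of $\Gamma$ fixing the extension preserves its nonempty support. It therefore lies in $\mathbb F_2$, and so is trivial.

For Turing equivalence, send $p$ to its code in $2^\omega$. This is a homomorphism by (2) and the computability of the shifts. For a weakly universal relation, $\theta$ exists by definition. ∎

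## 4. Proof of Theorem C

Fix $f$ and $t$. The degree of $f(t\oplus r)$ is unchanged by finite changes to $r$. If the distribution of $f(t\oplus r)$ has an atom, the zero-one law gives the first alternative of the theorem. So assume that it has no atoms.

Let $z$ be the join of $t$ with its complement. We will show that $\{n:z(n)=1\}$ is computably enumerable (c.e.) in $f(t\oplus r)$ for a set of $r$ of positive measure. For those $r$ we have $t\le_Tf(t\oplus r)$, and the zero-one law then finishes the proof.

### 4.1 A group encoding $z$

Let $\Bbbk$ be the field with two elements. For $d\ge1$, define matrices acting on the standard basis $\mathbf e_0,\dots,\mathbf e_{d-1}$ of $\Bbbk^d$ by
$$A_d\mathbf e_i=\mathbf e_{i+1}\ \ (i<d-1),\qquad A_d\mathbf e_{d-1}=0,\qquad Z_d\mathbf e_i=z(i)\mathbf e_i .$$
Let $A_d^*$ be the transpose of $A_d$. Let $R$ be the unital subring of $\prod_dM_d(\Bbbk)$ generated by $A=(A_d)$, $A^*=(A_d^*)$ and $Z=(Z_d)$. In each coordinate, $P=1-AA^*$ is the projection onto $\mathbf e_0$.

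Using block matrices, regard
$$\Gamma=EL_3(R)\quad\text{as a subgroup of}\quad K=\prod_{d\ge1}SL_{3d}(\Bbbk).$$
Let $\mu$ be the Haar probability measure on $K$. Every element of $\Gamma$ is computable from $t$.

For distinct $i,j,l$, the elementary matrices satisfy
$$e_{ij}(b)e_{ij}(c)=e_{ij}(b+c),\qquad[e_{ij}(b),e_{jl}(c)]=e_{il}(bc).\tag{3}$$
So $\Gamma$ is generated by the finite set $S$ of matrices $e_{ij}(c)$ with $c\in\{1,A,A^*,Z\}$. Each of these is its own inverse. A *word* will mean a formal word in these generators.

**Density.** For $i,j<d$, the $d$th coordinate of $A^iP(A^*)^j$ is the $(i,j)$ matrix unit. So $R$ projects onto $M_d(\Bbbk)$, and $\Gamma$ projects onto $EL_3(M_d(\Bbbk))=SL_{3d}(\Bbbk)$. These are pairwise nonisomorphic nonabelian finite simple groups. By Goursat's lemma, $\Gamma$ projects onto each finite product of them. Thus $\Gamma$ is dense in $K$.

**Encoding.** Put
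$$b_n=e_{12}\big(P(A^*)^nZA^nP\big),$$
and let $\Delta_n$ be the normal closure of $b_n$ in $\Gamma$. By (3), a word for $b_n$ can be computed from $n$ without knowing $z$. Taking products of conjugates of this word, we obtain uniformly c.e. sets $W_n$ of words representing exactly the elements of $\Delta_n$.

The $d$th coordinate of $b_n$ is the identity if $d\le n$. It equals that of $e_{12}(z(n)P)$ if $d>n$.

Let $\iota\colon K\to2^\omega$ be a measure-preserving Borel map with $\iota(r)\equiv_Tr$ for all $r$. For instance, read $r$ as the mixed-radix expansion of a number in $[0,1]$, and take its binary expansion. Define
$$F(r)=f(t\oplus\iota(r))\qquad(r\in K).$$
Every fiber of $F$ is $\mu$-null, and
$$F(\gamma r)\equiv_TF(r)\equiv_TF(r\gamma)\qquad(\gamma\in\Gamma).\tag{4}$$

Call a word $w$ *trivial* if it represents $1$. Call it *moving* if
$$\mu\{r:F(rw)\ne F(r)\}\ge15/16 .$$

**Lemma 4.1.** *If $z(n)=0$, every word in $W_n$ is trivial. If $z(n)=1$, some word in $W_n$ is moving.*

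*Proof.* If $z(n)=0$, then $b_n=1$.

Suppose $z(n)=1$. By density, $\overline{\Delta_n}$ is normal in $K$. For $d>n$, it contains the commutators of $b_n$ with the elements of the $d$th factor, and these are not all trivial. By simplicity it contains that factor. Hence it contains the open subgroup $\prod_{d>n}SL_{3d}(\Bbbk)$.

For each $r$, the set $\{g:F(rg)=F(r)\}$ is null. By Fubini, there is $g\in\overline{\Delta_n}$ with $F(rg)\ne F(r)$ for almost all $r$. For some $l$, therefore,
$$\mu\{r:F(rg){\restriction}l\ne F(r){\restriction}l\}>15/16 .$$
The left side is continuous in $g$, by continuity of translation in $L^1(K)$. So the inequality also holds for some $g\in\Delta_n$. ∎

### 4.2 Expansion

By density, the left action of $\Gamma$ has no nonzero invariant vector in the space $L^2_0(K)$ of mean-zero functions. By (F5), the operator $\frac12\big(1+\frac1{|S|}\sum_{c\in S}c\big)$ has norm less than $1$ on this space. Taking a power, we get a list $\gamma_1,\dots,\gamma_k\in\Gamma$, with repetitions allowed, such that
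$$(Q\xi)(r)=\frac1k\sum_{i=1}^k\xi(\gamma_ir)$$
has norm at most $1/16$ on $L^2_0(K)$.

For Borel $D\subseteq K$, let
$$D^+=\{r:\gamma_ir\in D\text{ for at least }k/4\text{ indices }i\}.$$
If $\mu(D)\le1/8$, then $Q(1_D-\mu(D))\ge1/8$ on $D^+$. Chebyshev's inequality gives
$$\mu(D)\le\tfrac18\implies\mu(D^+)\le\tfrac{64}{256}\mu(D)=\tfrac14\mu(D).\tag{5}$$

### 4.3 Computing translates

Let $\theta$ range over the finitely many maps $r\mapsto\gamma_i^{\pm1}r$ and $r\mapsto rc$, where $c\in S$. By (4), there is a least index $e_\theta(r)$ of a functional computing $F(\theta r)$ from $F(r)$. This is a Borel function of $r$.

Approximating Borel sets by clopen sets, we find $m$ and a Borel set $B$ with $\mu(B)\le1/32$ such that, off $B$, every $e_\theta(r)$ is given by a function of the first $m$ coordinates $r{\restriction}m$.

Let $\hat F(r)$ be $F(r)$ preceded by a fixed-length code for $r{\restriction}m$. Then $\hat F(r)\equiv_TF(r)$. Multiplication in $K$ is coordinatewise, so $(\theta r){\restriction}m$ depends only on $r{\restriction}m$. Using finitely many finite tables, we thus obtain Turing functionals $\Lambda_i^+,\Lambda_i^-,\Pi_c$ such that
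$$\Lambda_i^\pm(\hat F(r))=\hat F(\gamma_i^{\pm1}r),\qquad\Pi_c(\hat F(r))=\hat F(rc)\qquad(r\notin B).\tag{6}$$

**Lemma 4.2.** *From a word $w$ one can compute an index of a Turing functional $\Theta_w$ such that $\Theta_w(\hat F(r))=\hat F(rw)$ for all $r$ outside a Borel set $D_w$ of measure at most $1/16$.*

*Proof.* For the empty word, use the identity. Given $\Theta_w$ and $c\in S$, define $\Theta_{wc}$ as follows. On each input, run the $k$ functionals
$$\Lambda_i^-\circ\Pi_c\circ\Theta_w\circ\Lambda_i^+$$
in parallel. Return a value as soon as more than $k/2$ of them have returned it.

Put $D=D_w\cup Bw^{-1}\cup B(wc)^{-1}$, so that $\mu(D)\le1/8$. If $r\notin B$ and $\gamma_ir\notin D$, the $i$th composition computes
$$\hat F(r)\mapsto\hat F(\gamma_ir)\mapsto\hat F(\gamma_irw)\mapsto\hat F(\gamma_irwc)\mapsto\hat F(rwc).$$
So we may take $D_{wc}=B\cup D^+$. By (5), its measure is at most $1/32+1/32$. ∎

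### 4.4 Handling all words at once

**Lemma 4.3.** *For all $r$ in a set of measure at least $15/16$, there is a set of words that is c.e. in $F(r)$, contains every moving word, and contains no trivial word.*

*Proof.* Put $B_0=B$ and $B_{j+1}=B\cup B_j^+$. These sets increase. By (5) and induction, each has measure at most $1/16$. So $B_\infty=\bigcup_jB_j$ has measure at most $1/16$. If $r\notin B_\infty$, then $r\notin B$, and fewer than $k/4$ indices $i$ satisfy $\gamma_ir\in B_\infty$.

A *test* is an oracle program. Its *outcome* on an oracle is $1$ if it halts and $0$ otherwise. For a test $U$ and $\varepsilon\in\{0,1\}$, put
$$\operatorname{Err}_\varepsilon(U)=\{r\notin B_\infty:\text{the outcome of }U\text{ on }\hat F(r)\text{ is not }\varepsilon\}.$$
Let $U^\sharp$ be the test which, on oracle $y$, runs $U$ on all the $\Lambda_i^+(y)$ in parallel and halts when more than $k/2$ of the runs have halted. We claim that
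$$\operatorname{Err}_\varepsilon(U^\sharp)\subseteq\operatorname{Err}_\varepsilon(U)^+ .\tag{7}$$

Indeed, suppose $r\notin B_\infty\cup\operatorname{Err}_\varepsilon(U)^+$. By (6), the $i$th run has oracle $\hat F(\gamma_ir)$. For more than $k/2$ indices $i$, the point $\gamma_ir$ is outside both $B_\infty$ and $\operatorname{Err}_\varepsilon(U)$. These runs have outcome $\varepsilon$, so $U^\sharp$ does too.

For a word $w$, let $U_w$ be the test that halts on $y$ when it finds $n$ such that $\Theta_w(y)(n)$ converges to a value different from $y(n)$. By Lemma 4.2:

- if $w$ is trivial, then $\mu(\operatorname{Err}_0(U_w))\le1/16$;
- if $w$ is moving, then $\mu(\operatorname{Err}_1(U_w))\le1/8$.

Enumerate the words computably, without repetition, as $v_0,v_1,\dots$. Let $\tilde U_j$ be the result of applying $\sharp$ to $U_{v_j}$ a total of $j$ times. By (5) and (7), if $v_j$ is trivial or moving, the corresponding error set of $\tilde U_j$ has measure at most $4^{-j}/8$.

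By Borel–Cantelli, almost every $r\notin B_\infty$ lies in only finitely many of these error sets. For such $r$, a finite modification of
$$\{v_j:\tilde U_j\text{ halts on }\hat F(r)\}$$
is the required set. ∎

Let $r$ be as in Lemma 4.3, and let $W$ be the set of words it provides. By Lemma 4.1,
$$z(n)=1\iff W_n\cap W\ne\emptyset .$$
So $\{n:z(n)=1\}$ is c.e. in $F(r)$. Since $\iota$ preserves measure, this proves Theorem C. ∎

## 5. Proof of Theorem B

Alternatives (a) and (b) are incompatible, because under (a) the real $f(x)$ computes $h+1$ on a cone.

Let $\mathcal A$ be the set of $t$ such that $f(t\oplus r)$ lies in one fixed degree for almost every $r$. Equivalently, $f(t\oplus r)\equiv_Tf(t\oplus r')$ for almost every pair $(r,r')$. So $\mathcal A$ is Borel and Turing invariant. By (F2), either $\mathcal A$ or its complement contains a cone.

**Case 1: the complement of $\mathcal A$ contains a cone.** Let $t$ be in this cone. Apply Theorem C to each $t\oplus r_0$ and to each $t\oplus r_1$. By invariance and Fubini, for almost every $(r_0,r_1)$ the real $f(t\oplus r_0\oplus r_1)$ computes both $t\oplus r_0$ and $t\oplus r_1$.

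Hence the invariant Borel set $\{x:x\le_Tf(x)\}$ is cofinal. By (F2), alternative (a) holds.

**Case 2: $\mathcal A$ contains a cone.** We prove (b1) and (b2). Alternative (b) is (b2) with $\beta$ the identity.

For $t\in\mathcal A$, we have $f(t\oplus r)\equiv_Tf(t\oplus(r\oplus r'))$ for almost all $(r,r')$. So the invariant Borel set
$$\{x:f(x\oplus r')\equiv_Tf(x)\text{ for almost every }r'\}$$
contains $t\oplus r$ for almost every $r$. It is therefore cofinal, and (F2) gives (b1).

For (b2), fix $\beta$. Let $A_e$ be the Borel set of those $x$ for which $\Phi_e(x)$ is total and
$$\beta(g)\le^*\Phi_e(x)\quad\text{for every }g\le_Tf(x).$$
We show that $\bigcup_eA_e$ is cofinal.

Let $t$ be any point of the cone contained in $\mathcal A$. For $p=(a,s)\in X$, put $x_p=(t\oplus a)\oplus s$ and
$$\psi_i(p)=\begin{cases}\beta(\Phi_i(f(x_p)))&\text{if }\Phi_i(f(x_p))\text{ is total},\\0&\text{otherwise.}\end{cases}$$
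For every $a$ we have $t\oplus a\in\mathcal A$. Turing degrees are countable, so each $\psi_i(a,\cdot)$ takes only countably many values on a conull set. Let $p,p'$ be the matched pair given by Proposition 2.3, with $\Omega=2^\omega$.

By (2), $x_p\equiv_Tx_{p'}$, and so $f(x_p)\equiv_Tf(x_{p'})$. If $g\le_Tf(x_p)$, then $\beta(g)=\psi_i(p)=\psi_j(p')$ for some $i,j$. Hence $\beta(g)\le^*L(p)$. Since $L(p)\le_Tx_p$, the point $x_p\ge_Tt$ belongs to some $A_e$. This proves cofinality.

By (F2), some $A_e$ contains a compact set $D$ meeting every degree in a cone. The functional $\Phi_e$ is total, hence continuous, on $D$. So we can define
$$h_\beta(n)=\max_{x\in D}\Phi_e(x)(n).$$
For $x\in D$ and $g\le_Tf(x)$, we have $\beta(g)\le^*h_\beta$. By invariance of $f$, this holds for every $x$ in the cone, which proves (b2).

**Under determinacy.** In Sections 2, 4 and 5, Borelness was used only to obtain measurability, determinacy of the game in Lemma 2.2, and (F2). Under $\mathrm{ZF}+\mathrm{DC}+\mathrm{AD}$ these hold for arbitrary sets, so the same proof applies. ∎

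## 6. Consequences

**Corollary 6.1.** *Let $f$ be Borel and Turing invariant. Suppose that, for cofinally many $x$, the real $f(x)$ computes a function not dominated by any $x$-computable function. Then $f(x)\ge_Tx$ on a cone.*

*Proof.* Under (b), the bound $h$ is computable from every $x$ in some cone, which contradicts the hypothesis. ∎

**Corollary 6.2.** *There is no Borel Turing invariant $f$ such that $f(x)$ is $1$-generic relative to $x$ for all $x$ on a cone.*

*Proof.* If $y$ is $1$-generic relative to $x$, then no $x$-computable function dominates the increasing enumeration of $y$. So Corollary 6.1 would give $f(x)\ge_Tx$ on a cone. But a real that is $1$-generic relative to a noncomputable $x$ does not compute $x$. ∎

For Turing equivalence, Theorem A has the following sharper form.

**Corollary 6.3.** *If $\psi\colon2^\omega\to\omega^\omega$ is Borel and coarsely invariant for $\equiv_T$, then there is $h\in\omega^\omega$ such that $\psi(x)\le^*h$ on a cone.*

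*Proof.* Fix $t$, and for $p=(a,s)$ put $x_p=(t\oplus a)\oplus s$. By Lemma 3.1, Proposition 2.3 applies with every $\psi_i$ equal to $p\mapsto\psi(x_p)$. For the resulting matched pair, $x_p\equiv_Tx_{p'}$, so $\psi(x_p)\approx\psi(x_{p'})$. Therefore $\psi(x_p)\le^*L(p)$, and $L(p)\le_Tx_p$.

Thus the Borel sets $\{x:\Phi_e(x)\text{ is total and }\psi(x)\le^*\Phi_e(x)\}$ have cofinal union. As in Section 5, one function $h_0$ dominates $\psi(x)$ for all $x$ in a set meeting every degree in a cone. By coarse invariance, $h(n)=h_0(n)+n$ dominates $\psi(x)$ for every $x$ in that cone. ∎

## References

[B+] S. Brandt, Y.-J. Chang, J. Grebík, C. Grunau, V. Rozhoň and Z. Vidnyánszky, *On homomorphism graphs*, Forum Math. Pi 12 (2024).

[BJ] C. M. Boykin and S. Jackson, *Borel boundedness and the lattice rounding property*, in Advances in Logic, Contemp. Math. 425 (2007), 113–126.

[CM] C. T. Conley and A. S. Marks, *Distance from marker sequences in locally finite Borel graphs*, arXiv, November 2018.

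[CS] S. Coskey and S. Schneider, *Cardinal characteristics and countable Borel equivalence relations*, arXiv:1103.2312.

[EJ] M. Ershov and A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010), 303–347.

[HK] G. Hjorth and A. S. Kechris, *Rigidity theorems for actions of product groups and countable Borel equivalence relations*, Mem. Amer. Math. Soc. 177 (2005), no. 833.

[JKL] S. Jackson, A. S. Kechris and A. Louveau, *Countable Borel equivalence relations*, J. Math. Log. 2 (2002), 1–80.

[JS] V. F. R. Jones and K. Schmidt, *Asymptotically invariant sequences and approximate finiteness*, Amer. J. Math. 109 (1987), 91–114.

[K] M. Kassabov, *Universal lattices and unbounded rank expanders*, Invent. Math. 170 (2007), 297–326.

[KST] A. S. Kechris, S. Solecki and S. Todorcevic, *Borel chromatic numbers*, Adv. Math. 141 (1999), 1–44.

[LS] P. Lutz and B. Siskind, *Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions*, arXiv:2305.19646.

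[M] A. S. Marks, *A determinacy approach to Borel combinatorics*, J. Amer. Math. Soc. 29 (2016), 579–600.

[Ma] D. A. Martin, *Borel determinacy*, Ann. of Math. 102 (1975), 363–371.

[MSS] A. S. Marks, T. A. Slaman and J. R. Steel, *Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations*, in Ordinal Definability and Recursion Theory: The Cabal Seminar, Volume III, Cambridge University Press, 2016.

[SS] T. A. Slaman and J. R. Steel, *Definable functions on degrees*, in Cabal Seminar 81–85, Lecture Notes in Math. 1333, Springer, 1988, 37–55.

[St] T. Steifer, *On the nonuniversality of Turing equivalence*, arXiv:2612.13960.

[T] S. Thomas, *Martin's conjecture and strong ergodicity*, Arch. Math. Logic 48 (2009), 749–759.
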